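\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{{\mathbb N}}\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\sO}{{\mathcal O}}\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}\newcommand{\sT}{{\mathcal T}}
\newcommand{\m}{{\bf m}}\newcommand{\fa}{{\bf a}}\newcommand{\fp}{{\bf p}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\longto}{\longrightarrow}

\begin{document}
\title{Density and transcendence of $F$-thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

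\begin{abstract}
In every characteristic $p>0$ we exhibit a strongly $F$-regular quartic
hypersurface and a prime ideal in it for which every rational number
$\geq 122$ is an $F$-threshold.

We also construct a strongly $F$-regular standard graded hypersurface over
$\F_p$ whose diagonal $F$-threshold $c^{\m}(\m)$ is transcendental, and we
show that the $F$-thresholds of a maximal ideal can have accumulation points
of every finite order.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a Noetherian ring of characteristic $p>0$, and let $\fa$, $J$ be
proper ideals with $\fa\subseteq{\rm Rad}(J)$. The $F$-threshold of $\fa$ at
$J$ is
$$c^J(\fa)=\lim_{e\to\infty}\frac{\nu^J_{\fa}(p^e)}{p^e},\quad\mbox{where}\quad
\nu^J_{\fa}(q)=\max\{r\mid \fa^r\nsubseteq J^{[q]}\}.$$
These numbers come from [MTW] and [HMTW], and the limit exists by [DNP]. We
write $\sT(\fa)$ for the set of all $c^J(\fa)$, as $J$ varies.

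For a regular ring essentially of finite type over an $F$-finite field,
$\sT(\fa)$ is a discrete set of rational numbers ([BMS1]). This has been
extended to direct summands of such rings ([AHN]); see [JNQ] and [Ba] for
other classes of singular rings. In a two dimensional standard graded domain,
the $F$-thresholds of the graded maximal ideal $\m$ at graded ideals are
rational ([TrW]).

Musta\c{t}\u{a}, Takagi and Watanabe asked whether $\sT(\fa)$ can have a finite
accumulation point. Trivedi ([T], Theorem~1.1) showed that it can. In a cone
over a suitable curve of genus $g>1$ she found ideals $I_m$ with
$c^{I_m}(\m)=3/2+(g-1)/(dp^{m+m_0})$, for fixed $d$ and $m_0$. This is one
decreasing sequence of rational numbers, in a ring which is not $F$-pure. It
leaves the following open.

\vspace{5pt}
{\bf Question}.\quad How far from discrete can $\sT(\fa)$ be, and must it
consist of rational numbers? Do the answers change if $R$ is Gorenstein and
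strongly $F$-regular?
\vspace{5pt}

For such rings, of finite type over a perfect field, the $F$-jumping numbers
are discrete and rational ([BSTZ]). We show that for $F$-thresholds both
properties fail badly. Throughout, $k$ is a perfect field of characteristic
$p>0$; for instance $k=\F_p$.

\begin{thm}\label{t1}
Let $f\in k[x,y,z]$ be a cubic form defining an elliptic curve. Let
$$R=\frac{k[x,y,z,u,v_0,v_1,v_2,v_3,w,s_1,s_2]}{(v_0v_1v_2v_3-uf)}
\quad\mbox{and}\quad \fp=(x,y,z,u,v_0,\ldots,v_3,w).$$
Then $R$ is strongly $F$-regular, and every rational number $\geq122$ is equal
to $c^J(\fp)$ for some $\m$-primary ideal $J$.
\end{thm}

\begin{cor}\label{c1}
In this ring every real number $\geq 122$ is an accumulation point of
$\sT(\fp)$. The set $\sT(\fp)$ satisfies neither chain condition on any
interval in $[122,\infty)$ of positive length.
\end{cor}

Our second theorem concerns the most basic $F$-threshold of a graded ring.

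\begin{thm}\label{t2}
There is a strongly $F$-regular standard graded hypersurface $(S,\m)$ over $k$
such that $c^{\m}(\m)$ is transcendental. More precisely, for a power $b$ of
$p$ and rational numbers $r_1$ and $r_2\neq0$,
$$c^{\m}(\m)=r_1+r_2(3\kappa^2+\kappa),\quad\mbox{where}\quad
\kappa=\sum_{i\geq1}b^{-2^i}.$$
\end{thm}

We know of no earlier example of an irrational $F$-threshold $c^J(\fa)$, in any
Noetherian ring; the question is recorded as open in [Ba]. The closest results
concern other invariants. Brenner [Br] found irrational Hilbert--Kunz
multiplicities, and transcendental ones are the subject of the recent preprint
[THK]. Ajit [A] found algebraic irrational $F$-jumping numbers, in rings which
are not $\Q$-Gorenstein.

Next we return to the setting of [T], namely the maximal ideal and graded
ideals $J$. An accumulation point of order $r$ of a set is a point of its
$r^{th}$ derived set.

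\begin{thm}\label{t3}
Given $p$ and $g>1$, there are standard graded rings of the following two
kinds, over an algebraically closed field of characteristic $p$, in each of
which the set $\{c^J(\m)\mid J\mbox{ is graded}\}$ has accumulation points of
every finite order:
\begin{enumerate}
\item the two dimensional normal $\Q$-Gorenstein cone over a curve of genus
$g$ which is used in {\rm [T]};
\item a strongly $F$-regular hypersurface, for which moreover there are
transcendental accumulation points of every finite order.
\end{enumerate}
\end{thm}

The ideal $\fp$ in Theorem~\ref{t1} is neither principal nor $\m$-primary.
This is unavoidable: for ideals of these two kinds, in the local ring at $\m$
of a strongly $F$-regular standard graded ring, the set of $F$-thresholds is
nowhere dense (Proposition~\ref{p2}).

For the proofs we extend $c^J(\m)$ to an invariant $\alpha(M)$ of graded
modules of finite length. Up to an integer, every value of $\alpha$ is also
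attained over a strongly $F$-regular hypersurface. Semistable bundles of
unbounded rank on an elliptic curve give a dense set of values, and three
extra variables turn these into $F$-thresholds of one fixed ideal. The
transcendental value is a coordinate of the point where a parabola meets a
Cantor set. The parabola comes from the nef cone of an abelian surface, and
the Cantor set from the monomials in the powers of one polynomial.

Several of the ingredients have precedents. The round nef cone of a surface
was used to produce quadratic irrationalities by Cutkosky [C] and by Brenner
[Br], who also treats modules first and then passes to ideals. Fractal regions
defined by digit expansions occur for mixed test ideals in P\'erez [P]. The
splitting into cyclic modules in Lemma~\ref{l3} is the method of Han and Monsky
[HM]. Singh and Swanson [SS] carried a different pathology of Frobenius powers
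over to $F$-regular hypersurfaces. Theorem~\ref{t3} rests on Gieseker's bundles
[G], in the form given in [T].

Section~2 contains the basic properties of $\alpha$, and Section~3 the passage
to hypersurfaces. Theorems~\ref{t1}, \ref{t2} and \ref{t3} are proved in
Sections~4, 5 and 6 respectively.

\section{Preliminaries}

\begin{notations}
The letter $q$ stands for $p^e$. Unadorned tensor products of algebras and of
graded modules are over $k$. Let $A$ be a standard graded $k$-algebra with
graded maximal ideal $\m=\m_A$. We call an $A$-module $M$ {\em admissible} if
it is nonzero, graded, of finite length and generated in degree $0$. If
$M=A^\mu/N$, then its Frobenius pull back is $F^e_AM=A^\mu/N^{[q]}$, where
$N^{[q]}$ is generated by the vectors $(a_1^q,\ldots,a_\mu^q)$ with
$(a_1,\ldots,a_\mu)\in N$. This module is again admissible. We put
$$\tp M=\max\{j\mid M_j\neq0\}=\max\{j\mid \m^jM\neq0\}.$$
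\end{notations}

Suppose $A$ is generated by $n\geq1$ linear forms. By the pigeonhole principle,
\begin{equation}\label{e1}
A_j\subseteq(\m^{t+1})^{[q]}\quad\mbox{for}\quad j>qt+n(q-1).
\end{equation}

\begin{lemma}\label{l1}
For an admissible module $M$ we have
$$\tp F_A^eM+n\leq q(\tp M+n),$$
and the limit $\alpha_A(M)=\lim_{e\to\infty}(\tp F_A^eM)/q$ exists. Moreover
$$\alpha_A(A/J)=c^J(\m)\quad\mbox{and}\quad
\alpha_{A\otimes A'}(M\otimes M')=\alpha_A(M)+\alpha_{A'}(M').$$
\end{lemma}
\begin{proof}
If $t=\tp M$, then $(\m^{t+1})^{[q]}$ kills $F^e_AM$, so the inequality follows
from (\ref{e1}). Applied to the modules $F^e_AM$, it shows that
$(\tp F^e_AM+n)/q$ is nonincreasing in $e$. The two formulas follow from the
definitions.
\end{proof}

The next lemma reduces an arbitrary graded $J$ to the maximal ideal.

\begin{lemma}\label{l2}
Let $J\subset A$ be a graded $\m$-primary ideal. There are a standard graded
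algebra $(A',\m')$ and an integer $D>0$ such that
$$c^{\m'}(\m')=\frac{c^J(\m)+2D}{D+1}.$$
\end{lemma}
\begin{proof}
Choose $D>n+3$ such that $J$ is generated in degrees $\leq D$. Put
$B=A[w_1,w_2]$ and $H=JB+(w_1^D,w_2^D)$. Then
$$\tp(B/H^{[q]})=\tp(A/J^{[q]})+2Dq-2.$$
Let $V=H_{D+1}=H_D\cdot B_1$, and let $A'=k[V]$, graded so that $V$ has degree
$1$. The ideal generated by $H_D$ is $\m_B$-primary, so $H_DB_j=B_{j+D}$ for
all $j\geq j_0$, say. Hence $A'_j=B_{j(D+1)}$ for $j\geq j_0$, and
$$(A'/\m'^{[q]})_j=(B/(VB)^{[q]})_{j(D+1)}\quad\mbox{for}\quad j\geq q+j_0.$$
If $h$ is a generator of $H$ of degree $i\leq D$, then
$h\m_B^{D+1-i}\subseteq VB$. By (\ref{e1}), the ideals $(VB)^{[q]}$ and
$H^{[q]}$ therefore agree in degrees $\geq q(D+n+3)$. As $2D>D+n+3$, we get
$\tp(A'/\m'^{[q]})=\lfloor\tp(B/H^{[q]})/(D+1)\rfloor$ for $q\gg0$.
\end{proof}

We use Glassbrenner's criterion [Gl] in the following form. Let $Q$ be a
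polynomial ring over $k$, and let $h,c\in Q$ be forms such that $S=Q/(h)$ is a
domain, $c\neq0$ in $S$, and $S_c$ is regular. If $ch^{q-1}\notin\m_Q^{[q]}$
for some $q$, then $S$ is strongly $F$-regular.

\section{Passage to strongly $F$-regular hypersurfaces}

\begin{lemma}\label{l3}
Let $Q$ be a polynomial ring over $k$, let $\Phi\in Q$ be a nonzero form of
degree $\ell+1\geq2$, and let $S=Q[v_0,\ldots,v_\ell]/(v_0\cdots v_\ell-\Phi)$.
\begin{enumerate}
\item The ring $S$, and every polynomial ring over $S$, is strongly
$F$-regular.
\item Let $M$ be an admissible $Q$-module with $\Phi M=0$, regarded as an
$S$-module on which the $v_i$ act by $0$. Put $B=F^e_QM$, and assume that
\begin{equation}\label{e2}
\tp(B/\Phi^jB)\leq\tp(B/\Phi B)+\ell(j-1)\quad\mbox{for all }j\geq1.
\end{equation}
Then $\tp F^e_SM=\tp(B/\Phi B)+\ell(q-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\pi=v_0\cdots v_\ell$. The form $\pi-\Phi$ is linear in $v_0$ with coprime
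coefficients, so $S$ is a domain. The ring
$S_\Phi=Q_\Phi[v_1^{\pm1},\ldots,v_\ell^{\pm1}]$ is regular. The part of
$\Phi(\pi-\Phi)^{q-1}$ of highest degree in the $v_i$ is $\Phi\pi^{q-1}$, and
for $q>\ell+1$ it does not lie in the $q^{th}$ Frobenius power of the ideal of
variables. So $S$ is strongly $F$-regular. The same argument applies after
adding variables to $Q$. This proves (1).

As a $k[\pi]$-module, $k[v]/(v_0^q,\ldots,v_\ell^q)$ is the direct sum of the
cyclic modules $v^\beta k[\pi]/(\pi^{q-\max\beta})$, where $\beta$ runs over
the elements of $\{0,\ldots,q-1\}^{\ell+1}$ with $\min\beta=0$. Therefore, as
a graded vector space,
$$F^e_SM=\bigoplus_\beta v^\beta\cdot B/\Phi^{q-\max\beta}B.$$
Since $|\beta|\leq\ell\max\beta$, the hypothesis (\ref{e2}) shows that every
summand has top degree at most $\tp(B/\Phi B)+\ell(q-1)$. Equality holds for
$\beta=(0,q-1,\ldots,q-1)$.
\end{proof}

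\begin{prop}\label{p1}
For every standard graded $k$-algebra $A$ there is a strongly $F$-regular
standard graded hypersurface $S$ with the following property. For each
$t\geq0$ there is a graded Artinian quotient $U_t$ of a polynomial ring, with
$U_0=k$, and an integer $\lambda_t$, such that for every admissible $A$-module
$M$ with $\tp M\leq t$, the space $M\otimes U_t$ is an admissible $S$-module and
$$\alpha_S(M\otimes U_t)=\alpha_A(M)+\lambda_t.$$
If $M$ is cyclic, then so is $M\otimes U_t$. In particular
$c^{\m_S}(\m_S)=c^{\m_A}(\m_A)+\lambda_0$.
\end{prop}
\begin{proof}
Write $A=P/I$, where $P=k[x_1,\ldots,x_n]$ and $I\neq0$. Choose $d\geq1$ such
that $I$ is generated in degrees $\leq d$. Let $f_1,\ldots,f_r$ be a basis of
$I_d$, and let $I'$ be the ideal which they generate. Put
$$\gamma=\max\{2rd,4pn\}\quad\mbox{and}\quad
g=\sum_{i=1}^\gamma\prod_{j=1}^\gamma u_{ij}\in k[u],$$
where $u$ is a set of $\gamma^2$ variables. Let $g_1,\ldots,g_r$ be copies of
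$g$ in disjoint sets of variables. We define $S$ as in Lemma~\ref{l3}, with
$$Q=P\otimes k[u]^{\otimes r},\qquad\Phi=g_1f_1+\cdots+g_rf_r,\qquad
\ell=\gamma+d-1.$$
Let $a\geq0$ be the least integer with $p^a\geq t+1$, and let
$U_t=(k[u]/(u)^{[p^a]})^{\otimes r}$. Then $\Phi$ kills $M\otimes U_t$, because
each $f_i$ kills $M$.

Fix $e\geq1$. Put $q'=p^aq$, $U=k[u]/(u)^{[q']}$ and
$\omega=\tp U=\gamma^2(q'-1)$. Let $N=F^e_PM$, so that
$B=F^e_Q(M\otimes U_t)=N\otimes U^{\otimes r}$. Finally let $T=\tp(N/I'N)$. The
modules $N/I'N$ and $N/IN=F^e_AM$ agree in degrees $\geq d$, so $T/q$ tends to
$\alpha_A(M)$.

\vspace{5pt}
\noindent{\bf Claim 1}.\quad If $0\leq c<4\tp N$, then
$U_{\omega-c}\subseteq gU$.
\vspace{5pt}

\noindent{\underline{Proof of the claim}}:\quad First consider
$\bar U=k[u]/(u)^{[p]}$, and a nonzero form $h\in\bar U$ of degree $<\gamma$.
Pick a monomial of $h$. For some $i$ it involves none of
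$u_{i1},\ldots,u_{i\gamma}$, and then its product with $\prod_ju_{ij}$ is
nonzero. This product is not divisible by any other term of $g$, so it
survives in $gh$. Thus multiplication by $g$ is injective in degrees
$<\gamma$. By Gorenstein duality, $\tp(\bar U/g\bar U)\leq\gamma^2(p-1)-\gamma$.
Lemma~\ref{l1}, applied over the ring $k[u]/(g)$, now gives
$\tp(U/gU)\leq\omega-\gamma q'/p$. The claim follows, since
$$\gamma q'/p\geq4n(t+1)q\geq4(t+n)q>4\tp N.$$

The module $B$ is bigraded by the degrees in $x$ and in $u$, and $\Phi$ is
bihomogeneous. Let $C$ be the part of $B/\Phi B$ of $u$-degree $r\omega-c$. As
a $P$-module, it is a quotient of a direct sum of copies of $N$.

\vspace{5pt}
\noindent{\bf Claim 2}.\quad $C$ vanishes in $x$-degrees $>T+c/2$.
\vspace{5pt}

\noindent{\underline{Proof of the claim}}:\quad This is clear if
$c\geq2\tp N$. Assume $c<2\tp N$, and put $h=\lfloor c/\gamma\rfloor+1$. Let
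$\theta=y\otimes\theta_1\otimes\cdots\otimes\theta_r$ be a homogeneous element
of $B$ of $u$-degree $r\omega-c$. Since $c+(h-1)\gamma\leq2c$, we may apply
Claim~1 $h$ times and write $\theta_1=g^h\theta_1'$. Let
$\theta'=y\otimes\theta'_1\otimes\theta_2\otimes\cdots\otimes\theta_r$ and
$\Psi=\Phi-g_1f_1$. Then $\Psi^h\theta'=0$, because $\Psi^h$ raises the total
degree in the last $r-1$ factors by $h\gamma>c$. Hence
$$f_1^h\theta=(g_1f_1)^h\theta'\equiv(-\Psi)^h\theta'=0\pmod{\Phi B}.$$
By symmetry each $f_i^h$ kills $C$, so $(I')^{r(h-1)+1}C=0$. Since $C/I'C$
vanishes in $x$-degrees $>T$, the module $C$ vanishes in $x$-degrees
$>T+rd(h-1)$. As $rd(h-1)\leq rdc/\gamma\leq c/2$, the claim follows.

\vspace{5pt}
Give the variables $x$ weight $1$ and the variables $u$ weight $1/2$. By
Claim~2, all weights in $B/\Phi B$ are at most $T+r\omega/2$. The form $\Phi$
has weight $d+\gamma/2\leq\ell$. Filtering by the powers of $\Phi$, we see that
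all weights in $B/\Phi^jB$ are at most $T+r\omega/2+\ell(j-1)$. The degree
exceeds the weight by at most $r\omega/2$, so
$$\tp(B/\Phi^jB)\leq T+r\omega+\ell(j-1).$$
For $j=1$ this is an equality, because the part of $B/\Phi B$ of $u$-degree
$r\omega$ maps onto $N/I'N$. Thus (\ref{e2}) holds, and Lemma~\ref{l3} gives
the proposition with $\lambda_t=r\gamma^2p^a+\ell$.
\end{proof}

\section{Density of $F$-thresholds}

We first produce modules with prescribed $\alpha$. Their number of generators
is unbounded, but their top degree is bounded.

\begin{lemma}\label{l4}
Let $A=k[x,y,z]/(f)$, with $f$ as in Theorem~\ref{t1}. For each rational number
$c\in[13,15)$ there is an admissible $A$-module $M$ with $\tp M\leq16$ and
$\alpha_A(M)=c$.
\end{lemma}
\begin{proof}
Let $X={\rm Proj}~A$. Write $3(16-c)=a/n$ with $a,n$ positive integers; note
that $a/n>3$. Let $L$ be a line bundle of degree $an$ on $X$, and let
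$W=[n]_*L$, where $[n]$ is multiplication by $n$. Then $W$ has rank $n^2$ and
degree $\chi(W)=an$. Over $\bar k$, the bundle $[n]^*W$ has a filtration whose
quotients are translates of $L$. So all the bundles $W_e=F^{e*}W$ are
semistable, and $W_e(j)$ has slope $qa/n+3j$. Recall that a semistable bundle
on $X$ has $H^1=0$ if its slope is positive, and $H^1\neq0$ if its slope is
negative.

In particular $H^1(W(-1))=0$. By Castelnuovo--Mumford regularity ([Mu2],
Lecture~14), $W$ is globally generated and
$H^0(W)\otimes H^0(\sO_X(1))\to H^0(W(1))$ is onto. The kernel $K_1$ of the
evaluation map of $W$ therefore satisfies $H^1(K_1(1))=0$. Repeating the
argument with $K_1(2)$ in place of $W$, we obtain exact sequences
$$0\to K_1\to\sO_X^{b_0}\to W\to0,\qquad
0\to K_2\to\sO_X(-2)^{b_1}\to K_1\to0,$$
where $K_2(4)$ is globally generated. Hence $H^1((F^{e*}K_i)(j))=0$ for $j>4q$
and $i=1,2$. So if $N$ is the cokernel of $A(-2)^{b_1}\to A^{b_0}$, then
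$$(F^e_AN)_j=H^0(W_e(j))\quad\mbox{for}\quad j>4q.$$

Let $g_1=x^8$, and let $g_2$ be a form of degree $8$ with no zero on
$X\cap\{x=0\}$. Such a form exists because $H^1(\sO_X(7))=0$. Put
$M=N/(g_1,g_2)N$. Then $\tp M\leq\tp(A/(g_1,g_2))=16$. For $j>12q$, the Koszul
sequence
$$0\longto W_e(j-16q)\longto W_e(j-8q)^{2}\longto W_e(j)\longto0$$
gives $(F^e_AM)_j\cong H^1(W_e(j-16q))$. The bundle $W_e(j-16q)$ has slope
$3(j-cq)$, and $c>12$. Therefore $\tp F^e_AM=cq+O(1)$.
\end{proof}

The next lemma converts modules into ideals. The point is that the ring, the
ideal $\fp$ and the bound on $G$ do not depend on the number of generators of
$M$.

\begin{lemma}\label{l5}
Let $S$ be a standard graded algebra generated by $n$ linear forms. Let
$R=S[w,s_1,s_2]$ and $\fp=\m_SR+wR$. If $M$ is an admissible $S$-module and
$G\geq\tp M+n$ is an integer, then there is an $\m_R$-primary ideal $J$ with
$$c^J(\fp)=\alpha_S(M)+2G.$$
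\end{lemma}
\begin{proof}
Let $K=\m_S^{\tp M+1}$. Then $KM=0$, and $\tp(S/K^{[q]})<Gq$ by (\ref{e1}). Let
$e_1,\ldots,e_\mu$ be a basis of $M_0$. Put $m=\mu^2$, and write
$M^{\oplus\mu}=S^m/N$. Identify the standard basis of $S^m$ with the monomials
$s_1^is_2^{m-i}$, $1\leq i\leq m$. Then $N$ becomes a subset of $S[s_1,s_2]$,
and the element $(e_1,\ldots,e_\mu)$ of $M^{\oplus\mu}$ is represented by a
form $\chi\in k[s_1,s_2]$ of degree $m$. Define
$$J_0=(K)+(s_1,s_2)^{m+1}+(s_2^m)+(N)\subset S[s_1,s_2],\qquad
J=J_0R+(w^G-\chi).$$
We have $\chi^2\in J_0$, so $w^{2G}\in J$, and $J$ is $\m_R$-primary.

The ideal $J_0^{[q]}$ is extended from the subring $S[s_1^q,s_2^q]$, over which
$S[s_1,s_2]$ is free. Grade the corresponding quotient of $S[s_1^q,s_2^q]$ by
the degree in $s_1^q,s_2^q$. Its part of degree $0$ is $S/K^{[q]}$. Since
$KS^m\subseteq N$, its part of degree $m$ is
$S^m/N^{[q]}=(F^e_SM)^{\oplus\mu}$, and here $\chi^q$ corresponds to the tuple
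of generators of $F^e_SM$. Thus for $h\in S$,
$$h\in J_0^{[q]}\Longleftrightarrow h\in K^{[q]},\qquad
h\chi^q\in J_0^{[q]}\Longleftrightarrow hF^e_SM=0.$$

Now $R/J^{[q]}$ is free over $S[s_1,s_2]/J_0^{[q]}$ with basis
$1,w,\ldots,w^{Gq-1}$, and in it $w^{Gq}=\chi^q$ and $w^{2Gq}=0$. So
$hw^i\notin J^{[q]}$ holds in exactly two cases: when $i<Gq$ and
$h\notin K^{[q]}$, and when $Gq\leq i<2Gq$ and $hF^e_SM\neq0$. The ideal
$\fp^r$ is generated by the elements $hw^i$ with $h\in S_{r-i}$. As
$\tp(S/K^{[q]})<Gq$, we conclude that $\nu^J_{\fp}(q)=\tp F^e_SM+2Gq-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $P=k[x,y,z]$ and $S=P[u,v_0,\ldots,v_3]/(v_0v_1v_2v_3-uf)$. Then
$R=S[w,s_1,s_2]$ is strongly $F$-regular by Lemma~\ref{l3}(1).

Let $c$ and $M$ be as in Lemma~\ref{l4}, and put $M'=M\otimes k[u]/(u^{20})$.
Let $N=F^e_PM$ and $T=\tp(N/fN)=\tp F^e_AM$. By Lemma~\ref{l1}, $\tp N<19q$.
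Consider $B=F^e_{P[u]}M'=N\otimes k[u]/(u^{20q})$. For $i<20q$, the part of
$B/(uf)^jB$ of $u$-degree $i$ is $N$ if $i<j$, and is $N/f^jN$ if $i\geq j$.
Since $\tp(N/f^jN)\leq T+3(j-1)$, we get
$$\tp(B/(uf)^jB)\leq T+20q-1+3(j-1),$$
with equality for $j=1$. Lemma~\ref{l3}(2) now gives $\alpha_S(M')=c+23$.

We have $\tp M'\leq35$, and $S$ is generated by $8$ linear forms. By
Lemma~\ref{l5}, $c+23+2G\in\sT(\fp)$ for every integer $G\geq43$. As $c$ runs
over $[13,15)\cap\Q$, these numbers exhaust $[122,\infty)\cap\Q$.
\end{proof}

Corollary~\ref{c1} is an immediate consequence. Since the ideals $J$ are
$\m$-primary, both statements also hold in $R_{\m}$ and in its completion.

\section{A transcendental $F$-threshold}

We first show that a piecewise linear optimization over the degrees of a
multigraded ring can be expressed as an $F$-threshold. Inequalities between
vectors are meant coordinatewise, and $\one=(1,\ldots,1)$.

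\begin{lemma}\label{l6}
Let $A$ be a $\Z^\rho$-graded $k$-algebra and $J$ a proper homogeneous ideal.
Assume that $A$ is generated by finitely many homogeneous elements which are
nilpotent modulo $J$. Let $\Lambda:\R^\rho\to\R$ be the minimum of finitely
many affine functions with rational coefficients, and put
$$\Lambda_q=\max\{\Lambda(\delta/q)\mid(A/J^{[q]})_\delta\neq0\}.$$
Then $\lambda=\lim_{q\to\infty}\Lambda_q$ exists. Moreover there are a standard
graded algebra $(A',\m')$ and a graded $\m'$-primary ideal $J'$ such that
$c^{J'}(\m')\in\Q+\Q_{>0}\cdot\lambda$.
\end{lemma}
\begin{proof}
We may multiply $\Lambda$ by a positive integer and add an integer. So assume
$\Lambda=\min_{1\leq i\leq r}(\ell_i+c_i)$, where the $\ell_i$ are integral
linear forms and $c_i\in\N$. Regrade $A$ by $\Z^r$, using
$(\ell_1,\ldots,\ell_r)$. Adjoin to $A$ a variable of degree
$(c_1,\ldots,c_r)$, and add this variable to $J$. For the new pair $(A,J)$ put
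$$\beta_q=\max\{\min\nolimits_i\delta_i\mid(A/J^{[q]})_\delta\neq0\}\geq0.$$
Then $\beta_q=q\Lambda_q+O(1)$.

Write $A=P/I$, where $P=k[x_1,\ldots,x_n]$ has homogeneous variables, nilpotent
modulo $J$. Fix homogeneous generators of $I$, and homogeneous elements of $P$
which generate $J$. Choose $l\geq 1$ such that all these are polynomials of
ordinary degree $\leq l$ and such that $x_i^l\in J$ for all $i$. We add the
$x_i^l$ to the generators of $J$. Choose an integer $C\geq1$ with
$C\one-\deg x_i\geq\one$ for all $i$. Then
\begin{equation}\label{e3}
jC\one-\deg x^\alpha\geq j\one\quad\mbox{whenever}\quad|\alpha|\leq j.
\end{equation}

Let $Z=k[z_1,z_1',\ldots,z_r,z_r']$, where $z_i$ and $z_i'$ have as degree the
$i^{th}$ unit vector. For $a,a'\in\N^r$ we have $Z_aZ_{a'}=Z_{a+a'}$, and
\begin{equation}\label{e4}
\mbox{if $a\geq q(a'+\one)$, then each monomial of $Z_a$ is divisible by some
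$\zeta^q$, $\zeta\in Z_{a'}$.}
\end{equation}
Define a subalgebra $P'=\oplus_{j\geq0}P'_j$ of $P\otimes Z$ by
$$P'_j=\bigoplus_{|\alpha|\leq j}x^\alpha Z_{jC\one-\deg x^\alpha}
\subseteq(P\otimes Z)_{jC\one}.$$
It is generated by $P'_1$. Let $A'$ be the quotient of $P'$ by the ideal
generated by the spaces $yZ_{lC\one-\deg y}\subseteq P'_l$, where $y$ runs over
the generators of $I$. For an integer $D\geq1$, let $W\subset Z$ be the ideal
generated by all $z_i^{CD}$ and $z_i'^{\,CD}$. Let $J'\subset A'$ be generated
by $W_{DC\one}\subseteq P'_D$ and by the spaces $yZ_{lC\one-\deg y}$, where $y$
now runs over the generators of $J$.

\vspace{5pt}
\noindent{\bf Claim}.\quad There is $c_0$, independent of $D$ and $q$, such
that for $j\geq(D+c_0)q$ the natural map
$$(A'/J'^{[q]})_j\longto\big(A/J^{[q]}\otimes Z/W^{[q]}\big)_{jC\one}$$
is bijective.
\vspace{5pt}

\noindent{\underline{Proof of the claim}}:\quad Take $c_0$ larger than
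$(n+1)l$ and larger than all the coordinates of the vectors
$l(C\one-\deg x_i)$. Let $H'\subset P'$ and $H\subset P\otimes Z$ be the ideals
defining the two quotients. Call a monomial of $P\otimes Z$ {\em large} if it
is divisible by some $x_i^{lq}$, and {\em small} otherwise.

Large monomials lie in $H$, and small monomials of degree $jC\one$ lie in
$P'_j$. So the map is onto. By (\ref{e3}) and (\ref{e4}), a large monomial of
$P'_j$ is the product of the $q^{th}$ power of a monomial of
$x_i^lZ_{l(C\one-\deg x_i)}$ and a monomial of $P'_{j-lq}$. So it lies in $H'$.

The space $H_{jC\one}$ is spanned by large monomials and by elements of the
three forms
$$x^\alpha y\zeta,\qquad x^\alpha y^q\zeta,\qquad x^\alpha y^q\zeta.$$
Here $x^\alpha$ is small, $\zeta$ is a monomial of $Z$, and $y$ is a generator
of $I$, of $J$ or of $W$, respectively. Put $j'=l$, $lq$ or $Dq$ in the three
cases. Then $|\alpha|\leq nlq\leq j-j'$, and by (\ref{e3}),
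$$(j-j')C\one-\deg x^\alpha\geq q\one.$$
In the first case the element therefore lies in
$yZ_{lC\one-\deg y}\cdot P'_{j-l}$. In the other two cases, (\ref{e4}) shows
that it is the product of an element of $P'_{j-j'}$ and the $q^{th}$ power of a
generator of $J'$. So all these elements lie in $H'$. Since $P'_j$ is spanned
by monomials, $P'_j\cap H=H'_j$. This proves the claim.

\vspace{5pt}
The ring $Z/W^{[q]}$ is nonzero in degree $a$ exactly when
$0\leq a\leq(2CDq-2)\one$. Let $j\geq(D+c_0)q$. By (\ref{e3}), every degree
$\delta$ of $A/J^{[q]}$ satisfies $\delta\leq jC\one$. So the claim shows that
$(A'/J'^{[q]})_j\neq0$ if and only if $jC\leq2CDq-2+\beta_q$. Take
$D\geq c_0+2$. Then $J'$ is $\m'$-primary, and
$$\tp(A'/J'^{[q]})=\lfloor(2CDq-2+\beta_q)/C\rfloor.$$
Hence $\beta_q/q$ converges, by Lemma~\ref{l1}, and
$c^{J'}(\m')=2D+(\lim\beta_q/q)/C$.
\end{proof}

\begin{notations}\label{n2}
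Fix a power $b\geq160$ of $p$, and put
$$\eta=\frac1{b-1},\qquad\kappa=\sum_{i\geq1}b^{-2^i},\qquad
\theta=\sum_{1\leq i<j}b^{-2^i-2^j}.$$
Then $\kappa<2b^{-2}$ and $\kappa^2=\kappa-b^{-2}+2\theta$. Kempner [K] proved
that $\sum_{i\geq0}b^{-2^i}$ is transcendental for every integer $b\geq2$, so
$\kappa$ is transcendental. Consider the set of digits and the Cantor set
$$\sD=\{(0,4),(1,3),(2,1),(3,0)\},\qquad
\sC=\Big\{\sum_{n\geq1}d_nb^{-n}\ \Big|\ d_n\in\sD\Big\}\subset\R^2.$$
Let $\xi^*=\sum d_n^*b^{-n}\in\sC$ be the point with $d_n^*=(2,1)$ if $n=2^i$
with $i\geq1$, with $d_n^*=(3,0)$ if $n=2^i+2^j$ with $1\leq i<j$, and with
$d_n^*=(1,3)$ otherwise. Thus
$$\xi_1^*=\eta+\kappa+2\theta,\qquad
\xi_2^*=3\eta-2\kappa-3\theta=3\eta-\tfrac12(3\kappa^2+\kappa+3b^{-2}).$$
For $\xi\in\R^2$ define the symmetric matrix
$$\Gamma(\xi)=\begin{pmatrix}1&9\eta-3\xi_1-2\xi_2\\
9\eta-3\xi_1-2\xi_2&\xi_1-\eta-b^{-2}\end{pmatrix}.\quad\mbox{Then}\quad
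\Gamma(\xi^*)=\begin{pmatrix}1&\kappa\\ \kappa&\kappa^2\end{pmatrix}.$$
So $\xi^*$ lies on the parabola $\det\Gamma=0$, which is defined over $\Q$. We
write $\|\cdot\|$ for the largest absolute value of an entry of a matrix.
\end{notations}

We now construct a ring which detects $\sC$. Let $P=k[x,y,z_d\mid d\in\sD]$,
graded by $\Z^3$ with $\deg x=(1,0,0)$, $\deg y=(0,1,0)$ and
$\deg z_{(i,j)}=(-i,-j,1)$. The polynomial
$$f=\sum_{(i,j)\in\sD}z_{(i,j)}x^iy^j$$
has degree $(0,0,1)$. Let $A_1=P[u,v]/(uv-f)$, graded by $\Z^4=\Z^3\times\Z$
with $\deg u=(0,0,0,1)$ and $\deg v=(0,0,1,-1)$. Let $J_1\subset A_1$ be the
ideal generated by all the variables.

The Gorenstein ring $\bar P=P/\m_P^{[q]}$ has socle degree $(q-1)(-5,-7,4)$. We
parametrize the degrees $\delta\in\Z^4$ by integers $(a_1,a_2,\sigma,t)$, where
\begin{equation}\label{e5}
\delta=\big((q-1)(-5,-7,4)-(q-a_1,q-a_2,\sigma),\ q-t\big).
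\end{equation}
Let $\Sigma_q$ be the set of $(a_1,a_2,\sigma,t)$ with
$(A_1/J_1^{[q]})_\delta\neq0$. On $\Sigma_q$ we have $t\geq1$ and
$0\leq a_1,a_2\leq9q$, because nonzero monomials have all exponents $<q$. For
$1\leq t\leq q$, the part of $A_1/J_1^{[q]}$ with last degree $q-t$ is
$u^{q-t}\cdot\bar P/(f^t)$. By duality, for such $t$,
\begin{equation}\label{e6}
\begin{array}{c}
(a_1,a_2,\sigma,t)\in\Sigma_q\ \mbox{ if and only if }\ f^t
\mbox{ kills a nonzero}\\
\mbox{element of $\bar P$ of degree }(q-a_1,q-a_2,\sigma).
\end{array}
\end{equation}

\begin{lemma}\label{l7}
Let $q=b^n$ with $n\geq1$, and let $t_0=(q-1)/(b-1)$.
\begin{enumerate}
\item If $(a_1,a_2)=\sum_{i=1}^nd_i^*b^{n-i}$, then
$(a_1,a_2,0,t_0)\in\Sigma_q$.
\item If $(a_1,a_2,\sigma,t)\in\Sigma_q$ and $t\leq q$, then for every
$(U,V)\in\sC$,
$$\min\{a_1-qU,\ a_2-qV\}\leq8b(\sigma+|t-t_0|)+4.$$
\end{enumerate}
\end{lemma}
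\begin{proof}
We have $f^{t_0}=\prod_{i=1}^nf^{b^{n-i}}$. Its terms are indexed by the
sequences $(d_1,\ldots,d_n)\in\sD^n$. The term with this index has $z$-part
$\prod_iz_{d_i}^{b^{n-i}}$, which determines the sequence, and its exponents in
$(x,y)$ are $\sum_id_ib^{n-i}$.

(1) Of two distinct elements of $\sD$, each exceeds the other in one
coordinate. Comparing the first digit at which $(d_i)$ and $(d_i^*)$ differ, if
there is one, we see that every term of $f^{t_0}$ is divisible by $x^{a_1}$ or
by $y^{a_2}$. So $f^{t_0}$ kills the nonzero element $x^{q-a_1}y^{q-a_2}$ of
$\bar P$, and (\ref{e6}) applies.

(2) Let $h$ be an element as in (\ref{e6}). For some $0\leq i\leq|t-t_0|$, the
element $hf^i$ is nonzero and is killed by $f^{t_0}$. Replacing $h$ by $hf^i$
and $\sigma$ by $\sigma+i$, we may assume $t=t_0$. Lift $h$ to a homogeneous
polynomial. A monomial of degree $(q-a_1,q-a_2,\sigma')$ has degree
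$\sigma'\geq0$ in the $z_d$, and its exponents in $x$ and $y$ are at most
$q-a_1+4\sigma'$ and $q-a_2+4\sigma'$. In particular $a_1\leq q+4\sigma$, which
proves the assertion if $2\sigma\geq q$.

Assume $2\sigma<q$. Let $m\geq0$ be the least integer with $b^m>2\sigma$. Then
$m\leq n$ and $b^m\leq2b\sigma+1$. Write $f^{t_0}=f'f''$, where
$$f'=\prod_{0\leq i<m}f^{b^i}\quad\mbox{and}\quad
f''=\prod_{m\leq i<n}f^{b^i}.$$
The polynomial $hf'$ is nonzero, and its degree in the $z_d$ is less than
$b^m$. The $z$-parts of the terms of $f''$ are distinct $(b^m)^{th}$ powers.
So no cancellation occurs when $hf'$ is multiplied by $f''$.

Multiply any term of $hf'$ by the term of $f''$ indexed by the first $n-m$
digits of $(U,V)$. The resulting monomial occurs in $hf^{t_0}$, so it lies in
$\m_P^{[q]}$. Its degree in the $z_d$ is $\sigma+t_0<q$. Its exponents in $x$
and $y$ are at most $q-a_1+4b^m+qU$ and $q-a_2+4b^m+qV$. One of these two
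numbers is therefore $\geq q$. Since $4b^m\leq8b\sigma+4$, the assertion
follows.
\end{proof}

Next we construct a ring which detects the parabola. We identify $\Z^3$ with
the group of integral symmetric $2\times2$ matrices, by means of the basis
$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}2&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}2&1\\1&1\end{pmatrix}.$$
These three matrices are positive definite.

\begin{lemma}\label{l8}
Given $C_1>0$, there are an integer $D$ and a $\Z^3$-graded pair $(A_2,J_2)$,
satisfying the hypotheses of Lemma~\ref{l6}, with the following property. Let
$\gamma$ be an integral symmetric matrix with $\|\gamma\|\leq C_1q$. Then
$(A_2/J_2^{[q]})_{3Dq\one-\gamma}$ is nonzero if $\gamma$ is positive definite,
and is zero if $\gamma$ is not positive semidefinite.
\end{lemma}
\begin{proof}
Let $E$ be an elliptic curve over $k$, and let $X=E\times E$. Let
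$F_1,F_2,F_3$ be the fibres over the origin of the two projections and of the
addition map. Then $F_i^2=0$, and $F_i\cdot F_j=1$ for $i\neq j$. Put
$$L(\gamma)=\sO_X\big((\gamma_{11}-\gamma_{12})F_1+
(\gamma_{22}-\gamma_{12})F_2+\gamma_{12}F_3\big).$$
We have $L(\gamma)^2=2\det\gamma$, $L(\gamma)\cdot F_1=\gamma_{22}$ and
$L(\gamma)\cdot F_2=\gamma_{11}$. We use the following standard facts about
abelian surfaces (see [Mu1]). Effective divisors are nef. A line bundle with
positive square and positive degree on an ample divisor is ample. An ample
line bundle has nonzero sections and no higher cohomology. Thus $L(\gamma)$ is
ample if $\gamma$ is positive definite, and $H^0(L(\gamma))=0$ unless $\gamma$
is positive semidefinite.

Let $A_2=\oplus_{\delta\in\N^3}H^0(L(\delta))$. This algebra is finitely
generated, being the section ring of the ample tautological bundle on the
projectivization of a sum of three ample line bundles. By graded Noether
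normalization, for arbitrarily large $D$ there are
$g_1,g_2,g_3\in H^0(L(D\one))$ with no common zero. Let $J_2$ be generated by
$g_1,g_2,g_3$ and by all $(A_2)_\delta$ with $|\delta|\geq10D$.

Put $\delta=3Dq\one-\gamma$. If $D$ is large compared with $C_1$, then
$|\delta|<10Dq$ and $\delta-2Dq\one$ has positive coordinates. So
$(A_2/J_2^{[q]})_\delta$ is the cokernel of the map on global sections induced
by the last map in the Koszul complex of $g_1^q,g_2^q,g_3^q$,
$$0\to L(-\gamma)\to L(\delta-2Dq\one)^3\to L(\delta-Dq\one)^3\to
L(\delta)\to0.$$
The two middle terms have no higher cohomology. Hence this cokernel is
$H^2(L(-\gamma))\cong H^0(L(\gamma))^\vee$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Apply Lemma~\ref{l8} with
$C_1=1+\max\{\|\Gamma(\xi)\|\mid\xi\in[0,9]^2\}$. Let $A=A_1\otimes A_2$, graded
by $\Z^7$, and let $J=J_1A+J_2A$. Then
$A/J^{[q]}=A_1/J_1^{[q]}\otimes A_2/J_2^{[q]}$. We parametrize its degrees by
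$(a_1,a_2,\sigma,t)$ and $\gamma$, as in (\ref{e5}) and Lemma~\ref{l8}. Put
$$\xi=\frac{(a_1,a_2)}q,\qquad
\epsilon=\frac{|\sigma|}q+\Big|\frac tq-\eta\Big|+
\Big\|\frac\gamma q-\Gamma(\xi)\Big\|,\qquad K=20b(8b+1).$$
Up to an error $O(1/q)$, the normalized parameters are fixed rational affine
functions of the normalized degree. Hence, up to an error $O(1/q)$, the
quantity $\xi_2-K\epsilon$ is the value at the normalized degree of a function
$\Lambda$ as in Lemma~\ref{l6}.

\vspace{5pt}
\noindent{\bf Claim}.\quad $\lim_{q\to\infty}\Lambda_q=\xi_2^*$.
\vspace{5pt}

\noindent{\underline{Proof of the claim}}:\quad The limit exists, so it is
enough to consider $q=b^n$.

For the lower bound, take the point of $\Sigma_q$ given by Lemma~\ref{l7}(1).
To obtain $\gamma$, round down the entries of the positive semidefinite matrix
$q\Gamma(\xi^*)$ and add $3$ times the identity. Then $\gamma$ is positive
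definite, and for $q\gg0$ the ring $A/J^{[q]}$ is nonzero in the corresponding
degree. Here $\xi=\xi^*+O(1/q)$ and $\epsilon=O(1/q)$. So
$\Lambda_q\geq\xi_2^*-O(1/q)$.

For the upper bound, take any degree in which $A/J^{[q]}$ is nonzero, and put
$\Delta=\xi-\xi^*$. We must show that
\begin{equation}\label{e7}
\Delta_2\leq K\epsilon+O(1/q),
\end{equation}
with a constant depending only on $b$. Since $\Delta_2\leq9$, we may assume
$\epsilon<1/4$ and $\Delta_2>0$. Then $t\leq q$ and $\|\gamma\|\leq C_1q$. By
Lemma~\ref{l8}, $\gamma$ is positive semidefinite. Evaluating the quadratic
forms $\Gamma(\xi)$ and $\gamma/q$ at the vector $(-\kappa,1)$ gives
$$(1+6\kappa)\Delta_1+4\kappa\Delta_2\geq-(1+\kappa)^2\epsilon,
\quad\mbox{and so}\quad\Delta_1\geq-4\kappa\Delta_2-\epsilon.$$

Choose $i\geq1$ with $10b^{-i}\leq\Delta_2<10b^{1-i}$. Let $(U,V)\in\sC$ be
obtained from $\xi^*$ by replacing the digit $d_i^*$ with $(0,4)$. Since
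$d_i^*\neq(0,4)$, we have $U\leq\xi_1^*-b^{-i}$ and $V\leq\xi_2^*+4b^{-i}$.
Using $b^{-i}>\Delta_2/(10b)$ and $4\kappa\leq1/(20b)$, we obtain
$$\xi_1-U\geq\Delta_1+b^{-i}\geq\frac{\Delta_2}{20b}-\epsilon,\qquad
\xi_2-V\geq\Delta_2-4b^{-i}\geq\frac{\Delta_2}{20b}.$$
On the other hand $|t-t_0|\leq|t-q\eta|+1$, so Lemma~\ref{l7}(2) gives
$$\min\{\xi_1-U,\ \xi_2-V\}\leq8b\epsilon+(8b+4)/q.$$
Together these inequalities give (\ref{e7}), and the claim is proved.

\vspace{5pt}
Now apply Lemma~\ref{l6}, then Lemma~\ref{l2}, and then Proposition~\ref{p1}.
We obtain a strongly $F$-regular standard graded hypersurface $(S,\m)$ with
$c^{\m}(\m)\in\Q+\Q_{>0}\cdot\xi_2^*$. By the formula for $\xi_2^*$ in
Notations~\ref{n2}, this number has the stated form. It is transcendental
because $\kappa$ is.
\end{proof}

\begin{rmk}
The dimension of this hypersurface is very large, and we have not tried to
reduce it. By [TrW], a standard graded domain with $c^{\m}(\m)$ irrational
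cannot have dimension two.

The two constructions can also be combined. Let $(S_0,\m_0)$ be the ring of
Theorem~\ref{t2}, and let $A$ and $M$ be as in Lemma~\ref{l4}. Apply
Proposition~\ref{p1} to $A\otimes S_0$ and the modules $M\otimes k$, and then
apply Lemma~\ref{l5}. This gives a strongly $F$-regular hypersurface with a
prime ideal whose $F$-thresholds include all large elements of
$c^{\m_0}(\m_0)+\Q$. So even the transcendental $F$-thresholds of a single ideal
can be dense in a half-line.
\end{rmk}

\section{$F$-thresholds of the maximal ideal}

We need the following consequence of Gieseker's construction [G], which is
contained in Lemma~3.1 of [T] and its proof. Given $p$ and $g>1$, there are a
nonsingular projective curve $X$ of genus $g$ over an algebraically closed
field of characteristic $p$, an integer $\delta>0$, and rank two bundles $E_m$,
$m\geq0$, with trivial determinant, such that
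\begin{enumerate}
\item there are exact sequences $0\to L_m\to F^{m*}E_m\to L_m^{-1}\to0$, where
$L_m$ is a line bundle of degree $\delta$;
\item for some $n_0\geq3$, all the bundles $E_m\otimes K_X^{3n_0}$ are globally
generated.
\end{enumerate}
As in [T], we take $\sO_X(1)=K_X^{6n_0}$, of degree $d$, and
$A=\oplus_{j\geq0}H^0(\sO_X(j))$. This is a standard graded normal
$\Q$-Gorenstein domain, and $H^1(\sO_X(j))=0$ for $j\geq1$.

\begin{proof}[Proof of Theorem~\ref{t3}]
Fix $r\geq1$, and put $h=r2^r$. For $m_1,\ldots,m_r\geq0$, the bundle
$$W=E_{m_1}(1)\otimes\cdots\otimes E_{m_r}(1)$$
is globally generated, of rank $2^r$, with determinant $\sO_X(h)$. Since $X$ is
a curve, $W$ is generated by $2^r+1$ general sections. Dualizing the resulting
surjection gives an exact sequence
$$0\longto W^\vee\longto\sO_X^{2^r+1}\longto\sO_X(h)\longto0.$$
Let $J\subset A$ be generated by the forms of degree $h$ which define the last
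map. Then
$$(A/J^{[q]})_j\cong H^1\big((F^{e*}W^\vee)(j-hq)\big)\quad\mbox{for}\quad j>hq.$$
As $W^\vee\cong W(-2r)$ and $W$ is globally generated, the case $q=1$ shows
that $\tp(A/J)\leq h+2r$.

For $e\geq\max m_i$, the bundle $F^{e*}W^\vee$ has a filtration by subbundles
with successive quotients of rank one. The smallest of their degrees is
$-q(rd+\delta\sum_ip^{-m_i})$, and it is the degree of a quotient line bundle
of $F^{e*}W^\vee$. A line bundle on $X$ has $H^1=0$ if its degree exceeds
$2g-2$, and $H^1\neq0$ if its degree is negative. Therefore
$$c^J(\m)=h+r+\frac\delta d\,\big(p^{-m_1}+\cdots+p^{-m_r}\big).$$
Every sum of $i-1$ numbers of the form $p^{-m}$ is an accumulation point of the
set of sums of $i$ such numbers. By induction, $h+r$ is an accumulation point
of order $r$ of these $F$-thresholds. This proves (1).

Let $(S_0,\m_0)$ be the ring of Theorem~\ref{t2} over the same field, and let
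$S$ be the hypersurface which Proposition~\ref{p1} attaches to $A\otimes S_0$.
For fixed $r$, the cyclic modules $A/J\otimes k$ have top degree at most
$t=h+2r$. So all the numbers $c^J(\m)+c^{\m_0}(\m_0)+\lambda_t$ are
$F$-thresholds of $\m_S$ at graded ideals. They have the transcendental number
$h+r+c^{\m_0}(\m_0)+\lambda_t$ as an accumulation point of order $r$. This
proves (2).
\end{proof}

Finally we show that the density in Theorem~\ref{t1} cannot occur for the
maximal ideal, nor for a principal ideal. The gaps in part (1) are analogous to
those found for regular rings in [BMS2].

\begin{prop}\label{p2}
Let $(R,\m)$ be the localization of a strongly $F$-regular standard graded
$k$-algebra at its graded maximal ideal, and let $0\neq\fa\subseteq\m$.
\begin{enumerate}
\item If $\fa$ is principal, then $\sT(\fa)$ is nowhere dense.
\item If $\fa$ is $\m$-primary, then the closure of $\sT(\fa)$ is countable,
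hence nowhere dense.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\fa$ have $\mu$ generators. Since $R$ is $F$-pure,
$\nu^J_{\fa}(pq)\geq p\nu^J_{\fa}(q)$. By the pigeonhole principle,
$\fa^{q'(\nu+\mu)}\subseteq(\fa^{\nu+1})^{[q']}$ for all $\nu\geq0$ and all
powers $q'$ of $p$. Hence
\begin{equation}\label{e8}
\nu^J_{\fa}(q)/q\leq c^J(\fa)\leq(\nu^J_{\fa}(q)+\mu)/q.
\end{equation}

(1) Let $\fa=(h)$. Choose $q_0$ and an $R$-linear map $R^{1/q_0}\to R$ sending
$h^{1/q_0}$ to $1$. Then $h^\nu\notin J^{[q]}$ implies
$h^{\nu q_0+1}\notin J^{[qq_0]}$. With $\nu=\nu^J_{\fa}(q)$, the inequalities
(\ref{e8}) give $\nu+1/q_0\leq qc^J(\fa)\leq\nu+1$. So $\sT(\fa)$ misses the
open interval $(j/q,\ j/q+1/(qq_0))$, for all $j$ and $q$.

(2) Fix an integer $C$. If $c^J(\fa)\leq C$, then $\fa^{C+1}\subseteq J$ by
(\ref{e8}). Let $y_1,\ldots,y_l\in\m$ span $\m/\fa^{C+1}$ over $k$. Then $J$ is
one of the ideals
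$$J_\tau=\fa^{C+1}+\Big(\sum_j\tau_{ij}y_j\ \Big|\ 1\leq i\leq l\Big),
\qquad\tau\in k^{l^2}.$$
For each $q$, the function $\nu_q(\tau)=\nu^{J_\tau}_{\fa}(q)$ is determined by
linear algebra in the finite dimensional space $R/(\fa^{C+1})^{[q]}$. That is,
it depends only on the ranks of finitely many matrices with entries in
$k[\tau]$. For all $q$ together, the coefficients of these entries lie in a
countable subfield $k_0$.

Give ${\rm Spec}~k_0[\tau]$ the constructible topology, in which it is a
countable compact space, and let $Y$ be the closure of the image of $k^{l^2}$.
Each $\nu_q$ extends to a locally constant function on $Y$. By (\ref{e8}) and
continuity, $|\nu_q/q-\nu_{q'}/q'|\leq\mu/q$ on $Y$ for $q'\geq q$. So the
functions $\nu_q/q$ converge uniformly to a continuous function on $Y$. Its
image is compact and countable, and contains $\sT(\fa)\cap[0,C]$. As $C$ is
arbitrary, (2) follows.
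\end{proof}

\begin{thebibliography}{HMTW}

\bibitem[A]{A}{Ajit, R.}, {\it $F$-jumping numbers can be irrational},
arXiv:2605.26354.

\bibitem[AHN]{AHN}{\`Alvarez Montaner, J., Huneke, C.,
N\'u\~nez-Betancourt, L.}, {\it $D$-modules, Bernstein--Sato polynomials and
$F$-invariants of direct summands}, Adv. Math. 321 (2017), 298--325.

\bibitem[Ba]{Ba}{Badilla-C\'espedes, W.}, {\it $F$-invariants of
Stanley--Reisner rings}, arXiv:2003.13677.

\bibitem[BMS1]{BMS1}{Blickle, M., Musta\c{t}\u{a}, M., Smith, K.},
{\it Discreteness and rationality of $F$-thresholds}, Michigan Math. J. 57
(2008), 43--61.

\bibitem[BMS2]{BMS2}{Blickle, M., Musta\c{t}\u{a}, M., Smith, K.},
{\it $F$-thresholds of hypersurfaces}, Trans. Amer. Math. Soc. 361 (2009),
6549--6565.

\bibitem[BSTZ]{BSTZ}{Blickle, M., Schwede, K., Takagi, S., Zhang, W.},
{\it Discreteness and rationality of $F$-jumping numbers on singular
varieties}, Math. Ann. 347 (2010), 917--949.

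\bibitem[Br]{Br}{Brenner, H.}, {\it Irrational Hilbert--Kunz multiplicities},
arXiv:1305.5873.

\bibitem[C]{C}{Cutkosky, S.D.}, {\it Irrational asymptotic behaviour of
Castelnuovo--Mumford regularity}, J. Reine Angew. Math. 522 (2000), 93--103.

\bibitem[DNP]{DNP}{De Stefani, A., N\'u\~nez-Betancourt, L., P\'erez, F.},
{\it On the existence of $F$-thresholds and related limits}, Trans. Amer.
Math. Soc. 370 (2018), 6629--6650.

\bibitem[G]{G}{Gieseker, D.}, {\it Stable vector bundles and the Frobenius
morphism}, Ann. Sci. \'Ecole Norm. Sup. (4) 6 (1973), 95--101.

\bibitem[Gl]{Gl}{Glassbrenner, D.}, {\it Strong $F$-regularity in images of
regular rings}, Proc. Amer. Math. Soc. 124 (1996), 345--353.

\bibitem[HM]{HM}{Han, C., Monsky, P.}, {\it Some surprising Hilbert--Kunz
functions}, Math. Z. 214 (1993), 119--135.

\bibitem[HMTW]{HMTW}{Huneke, C., Musta\c{t}\u{a}, M., Takagi, S.,
Watanabe, K.}, {\it $F$-thresholds, tight closure, integral closure, and
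multiplicity bounds}, Michigan Math. J. 57 (2008), 463--483.

\bibitem[JNQ]{JNQ}{Jeffries, J., N\'u\~nez-Betancourt, L.,
Quinlan-Gallego, E.}, {\it Bernstein--Sato theory for singular rings in
positive characteristic}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem[K]{K}{Kempner, A.J.}, {\it On transcendental numbers}, Trans. Amer.
Math. Soc. 17 (1916), 476--482.

\bibitem[Mu1]{Mu1}{Mumford, D.}, {\it Abelian varieties}, Oxford University
Press (1970).

\bibitem[Mu2]{Mu2}{Mumford, D.}, {\it Lectures on curves on an algebraic
surface}, Annals of Math. Studies 59, Princeton University Press (1966).

\bibitem[MTW]{MTW}{Musta\c{t}\u{a}, M., Takagi, S., Watanabe, K.},
{\it $F$-thresholds and Bernstein--Sato polynomials}, European Congress of
Mathematics, Eur. Math. Soc., Z\"urich (2005), 341--364.

\bibitem[P]{P}{P\'erez, F.}, {\it On the constancy regions for mixed test
ideals}, arXiv:1208.5158.

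\bibitem[SS]{SS}{Singh, A.K., Swanson, I.}, {\it Associated primes of local
cohomology modules and of Frobenius powers}, Int. Math. Res. Not. (2004),
no.~33, 1703--1733.

\bibitem[THK]{THK}{\it Transcendental Hilbert--Kunz multiplicities}, preprint
(2026), arXiv:2607.28205.

\bibitem[T]{T}{Trivedi, V.}, {\it Nondiscreteness of $F$-thresholds}, Math.
Res. Lett. 27 (2020), 1885--1895. Numbering as in arXiv:1808.07321.

\bibitem[TrW]{TrW}{Trivedi, V., Watanabe, K.}, {\it Hilbert--Kunz density
functions and $F$-thresholds}, arXiv:1808.04093v1.

\end{thebibliography}
\end{document}
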